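# A short proof of the Grothendieck–Serre conjecture over an infinite field

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a new proof of the theorem of Fedorov and Panin that a generically trivial torsor under a reductive group scheme, over a regular semilocal domain containing an infinite field, is trivial. The usual analysis of bundles on the projective line is replaced by an elementary argument. We translate the poles of the Galois conjugates of a rational section until the problem of cancelling them is both solvable and Galois invariant. All reductive groups are treated at once, and only Zariski gluing is used.

## 1. Introduction

**Theorem** ([FP, Theorem 1]). *Let $R$ be a regular semilocal domain containing an infinite field $k$, and let $K$ be its fraction field. Let $G$ be a reductive $R$-group scheme and $E$ a $G$-torsor. If $E(K)\neq\emptyset$, then $E(R)\neq\emptyset$.*

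Applied to the torsors $\operatorname{Isom}(E_1,E_2)$, this shows that $H^1(R,G)\to H^1(K,G)$ is injective.

### Previous proofs

Groups defined over $k$ were treated by Colliot-Thélène and Ojanguren [CTO] and by Raghunathan [R]. Fedorov and Panin proved the theorem using [PSV] and Panin's purity theorems, and Panin [Pa] extended it to finite fields. Fedorov [F] and Česnavičius [Č1, Č2] simplified the proof. The shortest route known to me has two halves.

1. One builds a torsor on $\mathbb P^1_R$ that is $E$ at $0$ and trivial at $\infty$. This takes a presentation lemma, a finite étale cover of a relative curve that makes the group constant, a map to $\mathbb A^1_R$, and Nisnevich or formal patching.

2. One applies the *sectionwise constancy* theorem of Panin–Stavrova [PS] and Česnavičius–Fedorov [ČF, §3], which says that the two restrictions are isomorphic. Its proof passes to simply connected groups and modifies the torsor along an auxiliary étale divisor where the group is isotropic. It relies on the classification of torsors on the projective line over an arbitrary field [G1], and on results about Whitehead groups over Laurent series fields [G2].

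Liu's recent proof for all unramified regular local rings [L] also ends by invoking sectionwise constancy.

### What is new

The theorem is known; the proof is new. The main novelty is Section 4, which replaces the second half above. It uses only that $G$ is smooth and affine and contains a big cell after a Galois extension. It needs no classification of torsors on $\mathbb P^1$, simply connected covers, isotropy arguments, or Whitehead groups.

Section 5 replaces the first half by one twist and one Bertini argument. There is no auxiliary cover of a curve and no Nisnevich or formal patching. No earlier case of the conjecture is assumed, including those of tori and of discrete valuation rings. I do not treat finite fields or mixed characteristic.

Several ingredients are borrowed.

- Passing to a relative curve goes back to Quillen, Ojanguren and [CTO].
- The twist in Section 5 is a version of the isomorphism schemes used to equate groups in [PSV], viewed as in [DR].
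- Lemma 3 is a form of the known rigidity of the trivial bundle on $\mathbb P^1$ ([PSV, Proposition 9.6], [ČF, §3]). We prove it directly.
- The degeneration in Section 4 is in the spirit of Kollár's smoothing of combs with conjugate teeth [K]. Bruneaux and Scavia [BS] apply comb smoothing to torsors on curves over Henselian rings. Our parameter space is an affine space, so it has enough rational points without a Henselian hypothesis.

## 2. Inputs and plan

Besides basic scheme theory and descent, we use three standard facts. Let $k_0\subset k$ be the prime field.

**(A)** The regular $k_0$-algebra $R$ is a filtered colimit of smooth $k_0$-algebras (Popescu's theorem, [SP, Tag 07GC]).

**(B)** Over a normal Noetherian semilocal domain, a reductive group scheme becomes split, and a given torsor under it becomes trivial, over some connected finite étale Galois extension [SGA3, XXIV, 4.1.5–4.1.6].

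**(C)** A split reductive $k_0$-group $G_0$ has a dense open subscheme $V$, the big cell, that is isomorphic to a product of copies of $\mathbb A^1$ and $\mathbb G_m$. The group scheme $\operatorname{Aut}(G_0)$ is the semidirect product of $G_0^{\mathrm{ad}}$ and a constant group [SGA3, XXII, §4.1; XXIV, 1.3].

We make general choices by means of the following remark.

**(Gen)** *Given finitely many field extensions $\kappa_i/k$ and nonempty open sets $U_i\subset\mathbb A^n_{\kappa_i}$, some point of $k^n$ lies in every $U_i$.*

Indeed, $U_i$ contains the nonvanishing locus of a nonzero polynomial. Expand this polynomial in a $k$-basis of $\kappa_i$ and keep one nonzero component. Since $k$ is infinite, the product of these components does not vanish identically on $k^n$.

**Notation.** The group $G$ acts on $E$ on the right. By (B), fix a connected finite Galois extension $R'/R$ with group $\Gamma$, and compatible identifications
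$$G_{R'}=(G_0)_{R'},\qquad E_{R'}=(G_0)_{R'},$$
where $G_0$ is split over $k_0$. The ring $R'$ is semilocal and free as an $R$-module. The action of $\Gamma$ on points of $G$ and $E$ always refers to the $R$-structures of $G$ and $E$.

For a monic polynomial $h\in R[t]$, let $B$ and $B'=B\otimes_RR'$ be the $h$-adic completions of $R[t]$ and $R'[t]$. The element $h$ is a nonzerodivisor in both.

**Definition.** A *meromorphic point* of $E$ consists of a monic $h\in R[t]$ with $h(0)=0$ and a point $s\in E(B[1/h])$ whose image in $E(B'[1/h])=G_0(B'[1/h])$ lies in $V(B'[1/h])$.

The theorem follows at once from the next two propositions, which are proved in Sections 4 and 5.

**Proposition 1.** *If $E$ has a meromorphic point, then $E(R)\ne\emptyset$.*

**Proposition 2.** *If $E(K)\neq\emptyset$, then $E$ has a meromorphic point.*

## 3. Cousin problems

Let $S$ be a Noetherian $R$-scheme, and let $x$ be the coordinate on $\mathbb P^1_S$. Let $Z\subset\mathbb P^1_S$ be a closed subset disjoint from $\infty$, and let $U$ be an open neighbourhood of $Z$. A point of $E(U\setminus Z)$ is *regular along $Z$* if it extends to $U$. The extension is unique, also after any base change. This is because $Z$ is finite over $S$, so locally on $S$ it lies in the zero set of a monic polynomial.

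A *Cousin problem* over $S$ is a finite family of pairs $(Z_i,s_i)$, where

- the $Z_i\subset\mathbb P^1_S$ are closed, pairwise disjoint, and disjoint from $\infty$;
- $s_i\in E(U_i\setminus Z_i)$ for some open neighbourhood $U_i$ of $Z_i$.

A *solution* is an element $g\in G(\mathbb P^1_S\setminus\bigcup Z_i)$ such that $g(\infty)=1$ and each $s_ig$ is regular along $Z_i$.

**Lemma 3.** *For every Cousin problem over $S$ there is an open subscheme $S^\circ\subset S$ with the following property. The pullback of the problem along $S'\to S$ has a solution if and only if $S'\to S$ factors through $S^\circ$. The solution is then unique.*

*Proof.* Shrink each $U_i$ so that it meets no other $Z_j$. Glue the trivial torsor on $\mathbb P^1_S\setminus\bigcup Z_i$ to the torsors $E_{U_i}$ by the maps $g\mapsto s_ig$. This gives a $G$-torsor $\mathcal E$ on $\mathbb P^1_S$, trivialized at $\infty$. The set $\mathrm{Sol}(S')$ of solutions over $S'$ is the set of sections of $\mathcal E$ over $\mathbb P^1_{S'}$ with value $1$ at $\infty$.

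Two sections differ by a morphism $\mathbb P^1_{S'}\to G$, which factors through $S'$ because $G$ is affine. This proves uniqueness, and we may now assume that $S$ is affine.

The functor $\mathrm{Sol}$ is represented by an $S$-scheme of finite type. Indeed, $\mathcal E$ is affine and of finite type over $\mathbb P^1_S$. Choosing generators and relations presents it as the zero scheme of a $\mathbb P^1_S$-morphism between the total spaces of vector bundles $\mathcal O(a)^m$ and $\mathcal O(b)^n$, with $a,b\geq0$. The sections of these bundles form affine spaces over $S$. So the sections of $\mathcal E$ form the zero fibre of a morphism of affine spaces, and the condition at $\infty$ is closed.

The functor $\mathrm{Sol}$ is also formally smooth. Let $I$ be an ideal of square zero in an $\mathcal O(S)$-algebra $A$, and take a solution over $A/I$. Since $\mathcal E$ is smooth over $\mathbb P^1_S$, this section lifts over $A[x]$ and over $A[x^{-1}]$. The two lifts differ by an element of
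$$\ker\bigl(G(A[x^{\pm1}])\to G((A/I)[x^{\pm1}])\bigr)=\operatorname{Lie}(G)\otimes_R I[x^{\pm1}].$$
Since $I[x^{\pm1}]=I[x]+I[x^{-1}]$, the lifts can be corrected so that they agree. Multiplying the resulting section by the inverse of its value at $\infty$ gives a solution over $A$ that lifts the given one.

Thus $\mathrm{Sol}\to S$ is a smooth monomorphism, hence an open immersion [EGA, 17.9.1]. ∎

## 4. Translating poles: proof of Proposition 1

Let $(h,s)$ be a meromorphic point. Over $R'$ we approximate $s$ by a rational section $r$. Its polar behaviour along $Z=\{h=0\}$ is Galois invariant, but it acquires further poles along a set $T$. If the conjugates of $r$ are placed far apart on the line, all their poles can be cancelled at once. By Lemma 3 this stays true when the copies of $Z$ and of $T$ are moved independently to general positions. We then put the copies of $Z$ at rational positions and the copies of $T$ at conjugate positions.

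### Step 1. Approximation

Let $A=R'[t,1/u]$ with $u\in1+hR'[t]$. Then $A/h^n=B'/h^n$ for all $n$. Therefore
$$\text{an element of }A[1/h]\text{ lies in }A\iff\text{its image in }B'[1/h]\text{ lies in }B'.\tag{1}$$

*Claim. There are $p\in1+hR[t]$ and $r\in E(R'[t,1/(hp)])$ such that $r=\alpha s$ in $G_0(B'[1/h])$ for some $\alpha\in G_0(B')$.*

Give $B'[1/h]$ the ring topology in which the sets $h^nB'$ are a basis of neighbourhoods of $0$. The subring $R'[t,1/h]$ is dense. Approximate the coordinates $s_j$ of $s\in V(B'[1/h])$ by elements $r_j$ of this subring. For each $\mathbb G_m$-coordinate, also approximate $s_j^{-1}$ by an element $r_j^*$ of this subring.

For close approximations, each $r_jr_j^*$ lies in $1+hB'$, and hence in $1+hR'[t]$ by (1). Let $p\in1+hR[t]$ be the product of the elements $\sigma(r_jr_j^*)$ over all such $j$ and all $\sigma\in\Gamma$. Then $r=(r_j)$ is a point of $V(R'[t,1/(hp)])$. For the $\mathbb G_m$-coordinates, $r_j^{-1}=r_j^*(r_jr_j^*)^{-1}$ approximates $s_j^{-1}$.

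Fix an affine embedding of $G_0$. The coordinates of $rs^{-1}$ are polynomials in the coordinates of $r$ and $s$ and the inverses of their $\mathbb G_m$-coordinates. At $r=s$ these polynomials take values in $k_0\subset B'$. Since $B'$ is open, $rs^{-1}\in G_0(B')$ for close enough approximations. This proves the claim.

The closed subsets
$$Z=\{h=0\},\qquad T=\{p=0\}\cup\{t=\infty\}$$
of $\mathbb P^1_R$ are disjoint. We keep the same names for their base changes. Since $h$ is monic and $p(0)=1$, (Gen) gives $c\in k$ with $h(c)p(c)\in R^\times$.

From now on we use the coordinate $x=1/(t-c)$ on $\mathbb P^1$. Translations and the symbol $\infty$ refer to $x$. Thus $Z$ and $T$ avoid $\infty$, and we have the conjugates
$$r_\sigma=\sigma(r)\in E\bigl(\mathbb P^1_{R'}\setminus(Z\cup T)\bigr),\qquad\sigma\in\Gamma.$$

Let $U\subset\mathbb P^1_{R'}$ be an open neighbourhood of $Z$, and let $g\in G(U\setminus Z)$. Then for every $\sigma\in\Gamma$,
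$$r_\sigma g\text{ is regular along }Z\iff sg\in E(B').\tag{2}$$
To see this for $\sigma=1$, shrink $U$ to $\operatorname{Spec}A$, with $A$ as in (1) and $u$ divisible by $p$. Since $E$ is affine, (1) shows that $rg$ is regular along $Z$ exactly when $rg=\alpha sg$ lies in $E(B')$. This is equivalent to $sg\in E(B')$. For general $\sigma$, apply this case to $\sigma^{-1}(g)$ and use $\sigma(s)=s$.

### Step 2. A family of Cousin problems

For parameters $a=(a_\sigma)_{\sigma\in\Gamma}$ and $b=(b_\sigma)_{\sigma\in\Gamma}$, let $\mathcal C(a,b)$ be the family of pairs
$$\bigl(Z+a_\sigma,\ r_\sigma(x-a_\sigma)\bigr),\qquad\bigl(T+b_\sigma,\ r_\sigma(x-b_\sigma)\bigr),\qquad\sigma\in\Gamma.$$
Let $S\subset\mathbb A^{2|\Gamma|}_{R'}$ be the locus where these $2|\Gamma|$ closed sets are pairwise disjoint. It is open because $\mathbb P^1$ is proper. Over $S$, the family is a Cousin problem. Let $S^\circ\subset S$ be the open set given by Lemma 3.

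*Claim. For every residue field $\kappa$ of $R'$, the fibre $S^\circ_\kappa$ is nonempty.*

Work over $\kappa$. The set $W=Z\cup T$ is the zero set of a nonconstant monic polynomial $w\in\kappa[x]$. Choose distinct elements $c_\sigma\in k$, and let $\varepsilon$ be a new variable. Let $W_\sigma\subset\mathbb P^1_{\kappa[\varepsilon]}$ be the zero set of
$$\varepsilon^{\deg w}\,w\bigl((x-c_\sigma)/\varepsilon\bigr)\in\kappa[\varepsilon][x],$$
which is monic in $x$. The fibre of $W_\sigma$ is $c_\sigma+\varepsilon W$ for $\varepsilon\neq0$, and it is $\{c_\sigma\}$ for $\varepsilon=0$. Away from $W_\sigma$, the fraction $(x-c_\sigma)/\varepsilon$ defines a morphism to $\mathbb P^1_\kappa\setminus W$. Hence the pairs
$$\Bigl(W_\sigma,\ r_\sigma\bigl((x-c_\sigma)/\varepsilon\bigr)\Bigr),\qquad\sigma\in\Gamma,$$
form a Cousin problem over the open neighbourhood of $\varepsilon=0$ where the $W_\sigma$ are disjoint.

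At $\varepsilon=0$ the prescribed sections are the constants $r_\sigma(\infty)$, so $g=1$ is a solution. By Lemma 3 there is a solution $g$ for some value $\varepsilon\in k^\times$. Put $a_\sigma=b_\sigma=c_\sigma/\varepsilon$. Then $(a,b)\in S(\kappa)$, and $g(\varepsilon x)$ solves $\mathcal C(a,b)$. This proves the claim.

### Step 3. A Galois invariant member of the family

Let $(\omega_j)$ be a basis of $R'$ over $R$. The matrix $(\sigma(\omega_j))_{\sigma,j}$ is invertible because $R'/R$ is Galois. So $b_\sigma=\sum_j\beta_j\,\sigma(\omega_j)$ is a linear change of coordinates over $R'$. Apply (Gen), in the coordinates $(a_\sigma,\beta_j)$, to the fibres of $S^\circ$ over the closed points of $\operatorname{Spec}R'$. We obtain an $R'$-point $(a,b)$ with
$$a_\sigma\in k,\qquad b_\sigma=\sigma(\beta)\ \text{ for some }\beta\in R',$$
that sends every closed point into $S^\circ$. Since $S^\circ$ is open, $(a,b)\in S^\circ(R')$.

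Let $g$ be the unique solution of $\mathcal C(a,b)$ over $R'$. Its domain is $\Gamma$-stable, because $Z$ and $T$ are defined over $R$. By (2), it is characterized by the following conditions:

1. $g(\infty)=1$;
2. $s\cdot g(x+a_\sigma)\in E(B')$ for all $\sigma$;
3. $r_\sigma(x)\cdot g(x+\sigma(\beta))$ is regular along $T$ for all $\sigma$.

An element $\tau\in\Gamma$ preserves conditions 1 and 2, since it fixes $s$ and every $a_\sigma$. It permutes the conditions in 3 by $\sigma\mapsto\tau\sigma$. Thus $\tau(g)$ is also a solution, and so $\tau(g)=g$.

It follows that $s\cdot g(x+a_1)$ is a $\Gamma$-invariant point of $E(B')$. Since $h(0)=0$, setting $t=0$ defines a $\Gamma$-equivariant homomorphism $B'\to R'$. We obtain a point of $E(R')^\Gamma=E(R)$. ∎

## 5. Cutting out a curve: proof of Proposition 2

We may assume that $G$ is not the trivial group.

### Step 1. The torsor as a twist

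The automorphism group of the pair (group $G_0$, trivial torsor $G_0$) is $G_0\rtimes\operatorname{Aut}(G_0)$. An element $(g,\theta)$ acts on the torsor by $v\mapsto g\,\theta(v)$. The pair $(G,E)$ is given by a cocycle of $\Gamma$ with values in the $R'$-points of this group.

Since $R'$ is connected, the projection of this cocycle to the constant group in (C) is a homomorphism, and it has finite image. So the cocycle takes values in a smooth affine $k_0$-subgroup $H$ containing the translations $G_0$. It defines an $H$-torsor $Q\to\operatorname{Spec}R$ with an $R'$-point. We write all $H$-actions on the left.

For an affine $k_0$-scheme $M$ with an $H$-action, let $M^Q=(Q\times_{k_0}M)/H$ be its twist. This is an affine $R$-scheme, functorial in $M$. By descent:

- there is a natural identification $(M^Q)_{R'}=M_{R'}$;
- for an $R$-algebra $A$, the set $M^Q(A)$ is the set of $H$-equivariant morphisms $Q_A\to M$;
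- for the action on $G_0$ just described, $(G_0)^Q=E$, compatibly with our identification over $R'$.

### Step 2. A smooth pointed $R$-scheme with a rational map to $E$

Since $E(K)\neq\emptyset$, there is an equivariant morphism $Q_{R[1/\delta]}\to G_0$ for some nonzero $\delta\in R$. By (A) and a limit argument [EGA, §8], these data descend to a smooth $k_0$-algebra. We obtain:

- a morphism $\operatorname{Spec}R\to X$ to a smooth connected affine $k_0$-scheme;
- an $H$-torsor $P\to X$ that pulls back to $Q$;
- a nonempty principal open $X_1\subset X$ and an equivariant morphism $\varphi:P_{X_1}\to G_0$.

The $k_0$-scheme $P$ is smooth and affine, of pure dimension $m\geq1$. The open set $P_{X_1}$ is dense in $P$. Moreover, $\varphi^{-1}(V)$ meets every geometric $G_0$-orbit in $P_{X_1}$ in a dense subset, since $\varphi(gy)=g\varphi(y)$. So we can choose $f\in k_0[P]$ such that $P_f$ is dense in $P$ and contained in $\varphi^{-1}(V)$.

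Embed $P$ equivariantly as a closed subscheme of a finite-dimensional representation $L$ of $H$. The vector bundle $L^Q$ is free because $R$ is a semilocal domain. We get a closed subscheme
$$Y=P^Q\subset L^Q\cong\mathbb A^N_R,$$
smooth over $R$ of pure relative dimension $m$. The equivariant map $Q\to P$ is an $R$-point of $Y$. After a translation, we may assume that this point is the origin.

Regard $f$ as a function on $Y_{R'}=P_{R'}$, and let $F\in\mathcal O(Y)$ be its norm. Then $(Y_F)_{R'}\subset(P_f)_{R'}$. So the twist of $\varphi$ restricts to an $R$-morphism
$$\psi:Y_F\to E$$
whose base change to $R'$ lands in $V_{R'}$.

We also need to control $\{F=0\}$ at infinity. The set $\{f=0\}\subset P$ has dimension at most $m-1$. Its closure in the projective completion of $L$ therefore meets the hyperplane at infinity in dimension at most $m-2$. (Negative dimension means empty.) The identification $L_{R'}=\mathbb A^N_{R'}$ is affine-linear, so it extends to the projective completions.

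Base change this closure to $R'$, and let $D$ be its image under the finite map $\mathbb P^N_{R'}\to\mathbb P^N_R$. Then $D$ is closed, its affine part is the subset $\{F=0\}$ of $Y$, and its part at infinity $D_\infty$ has fibres of dimension at most $m-2$ over $R$.

### Step 3. The curve

Consider tuples $q=(q_1,\dots,q_{m-1})$ of polynomials on $\mathbb A^N$ of degree at most $2$ with zero constant term. Let $\Omega$ be an algebraic closure of the residue field at a closed point of $\operatorname{Spec}R$. A general tuple $q$ over $\Omega$ has the following two properties.

1. At every $y\in Y(\Omega)$ with $q(y)=0$, the differential $dq$ has rank $m-1$ on $T_yY_\Omega$.
2. The quadratic parts of the $q_i$ have no common zero on $(D_\infty)_\Omega$.

For $m=1$ there is nothing to prove. For $m\geq2$, property 2 follows from the dimension bound on $D_\infty$. For property 1, first let $y\neq0$. The value and differential of $q_i$ at $y$ can be prescribed arbitrarily: multiply an affine-linear function by a linear form that does not vanish at $y$. So the conditions $q(y)=0$ and $\operatorname{rank}dq_y<m-1$ together have codimension $(m-1)+2$. This exceeds $\dim Y_\Omega=m$, so a general $q$ has no such $y$. At $y=0$ the differential is arbitrary, and so it has full rank for general $q$.

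By (Gen), choose $q$ with coefficients in $k$ that has both properties at every closed point of $\operatorname{Spec}R$. Put $C=Y\cap\{q=0\}$. It contains the origin.

The scheme $C\cap\{F=0\}$ is finite over $R$. Indeed, the degree $2$ homogenizations of the $q_i$ cut out a closed subset of $D$. By property 2, this subset misses the hyperplane at infinity on the closed fibres, and hence everywhere by properness. So $C\cap\{F=0\}$ is both affine and projective over $R$.

By property 1 and the Jacobian criterion, $C$ is smooth of relative dimension $1$ over $R$ at every point of its closed fibres. Replace $C$ by the open subscheme where this holds. It still contains the origin and $C\cap\{F=0\}$, because these are finite over $R$ and it contains their closed points.

Both of these subschemes are relative effective Cartier divisors on $C$. For the second, note that $F$ has finitely many zeros on each smooth fibre [SP, Tag 062Y]. Let $\Sigma$ be their sum and $d$ its degree. For every $n\geq1$, the ring $\mathcal O(n\Sigma)$ of functions on the subscheme $n\Sigma$ is a free $R$-module of rank $nd$.

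### Step 4. A coordinate along $\Sigma$

By (Gen), choose a linear form $t$ on $\mathbb A^N$ with coefficients in $k$ such that, for each $\Omega$ as above, $t$ is injective on the finite set $\Sigma(\Omega)$ and is nonzero on the tangent lines to $C_\Omega$ at these points. Then $t$ embeds $(n\Sigma)_\Omega$ as a closed subscheme of $\mathbb A^1_\Omega$. By Nakayama's lemma, $R[t]\to\mathcal O(n\Sigma)$ is surjective for all $n$.

Let $h$ be the characteristic polynomial of $t$ acting on $\mathcal O(\Sigma)$. It is monic of degree $d$, and $h(t)$ vanishes on $\Sigma$ by Cayley–Hamilton. Since $\Sigma$ contains the origin, $h(0)=0$. The induced maps
$$R[t]/(h^n)\to\mathcal O(n\Sigma)$$
are surjections between free modules of the same rank, so they are isomorphisms. In the limit we get a homomorphism
$$\mathcal O(Y)\to\varprojlim_n\mathcal O(n\Sigma)=B.$$

The function $h(t)$ vanishes on the subscheme $C\cap\{F=0\}$ of $2\Sigma$, so $h\in FB+h^2B$. Since $1+hB\subset B^\times$, it follows that $F$ divides $h$ in $B$. We therefore have a morphism $\operatorname{Spec}B[1/h]\to Y_F$. Let $s$ be its composite with $\psi$. Then $(h,s)$ is a meromorphic point of $E$. ∎

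This completes the proof of the theorem.
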